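# Iterated folding and sharp stability for the Bucur–Henrot inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bucur and Henrot proved that two equal balls maximize the second nontrivial Neumann eigenvalue among sets of given volume in $\mathbb R^N$. We improve this theorem, and its recent harmonic-mean form, in two ways. First, we extend it to every index: the harmonic mean of $\mu_k,\dots,\mu_{k+N-1}$ is at most the first nontrivial eigenvalue of a ball of volume $2^{1-k}|\Omega|$. This proves Pólya's conjecture for the first $N$ nontrivial Neumann eigenvalues. Second, for $k=2$ we find the optimal stability estimate in terms of the Fraenkel 2-asymmetry. The modulus is $t^{(N+2)/2}$ for $N\ge3$ and of order $t^2/\log(1/t)$ for $N=2$.

## 1. Introduction

Let $N\ge2$. A nonempty bounded open set $\Omega\subset\mathbb R^N$ is *regular* if $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$. Its Neumann eigenvalues are $0=\mu_0\le\mu_1\le\cdots$, and we put $1/0=+\infty$. Let $B$ be the unit ball, $\omega_N=|B|$ and $\lambda=\mu_1(B)$. Define the scale-invariant quantity
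$$
D_k(\Omega)=\Big(\frac{2^{k-1}\omega_N}{|\Omega|}\Big)^{2/N}\sum_{j=k}^{k+N-1}\frac1{\mu_j(\Omega)}-\frac N\lambda .
$$

### Known results

Szegő [Sz] and Weinberger [We] proved that the ball maximizes $\mu_1$. Following the work of Girouard, Nadirashvili and Polterovich [GNP] on simply connected planar domains, Bucur and Henrot [BH] proved
$$
|\Omega|^{2/N}\mu_2(\Omega)\le\mu_2^*:=(2\omega_N)^{2/N}\lambda, \tag{1}
$$
with equality only if $\Omega$ is a.e. the union of two disjoint equal balls. The best results we know in this direction are the following.

* **Harmonic means.** He, Li and Tang [HLT] proved the Ashbaugh–Benguria conjecture $D_1\ge0$. Chen and Yang [CY] proved $D_2\ge0$, which implies (1) and answers a question of Bucur, Martinet and Nahon.

* **Stability.** Let $\mathcal A_2(\Omega)$ be the infimum of $|\Omega\triangle(B'\cup B'')|/|\Omega|$ over disjoint balls $B',B''$ of volume $|\Omega|/2$. Wang and Wu [WW] (see also [Li]) proved $\mu_2^*-|\Omega|^{2/N}\mu_2\ge c_N\mathcal A_2^{N+1}$.

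* **Higher eigenvalues.** Pólya conjectured that
$$
\mu_k(\Omega)\le4\pi^2\Big(\frac{k}{\omega_N|\Omega|}\Big)^{2/N}. \tag{2}
$$
For arbitrary regular sets this is known for $k=1,2$, by [We] and [BH]; see the account in [DS]. Kröger [Kr] proved (2) for all $k$ with the extra factor $(\frac{N+2}2)^{2/N}$.

### New results

**Theorem 1.** *For every regular $\Omega\subset\mathbb R^N$ and every $k\ge1$ we have $D_k(\Omega)\ge0$. In particular,*
$$
|\Omega|^{2/N}\mu_k(\Omega)\le(2^{k-1}\omega_N)^{2/N}\lambda. \tag{3}
$$

The cases $k\ge3$ are new.

**Corollary 2.** *Pólya's inequality (2) holds, strictly, for every regular $\Omega\subset\mathbb R^N$ and every $1\le k\le N$.*

For example, in $\mathbb R^3$ we get $|\Omega|^{2/3}\mu_3<28.4$. Pólya's conjectured bound is about $31.6$, and Kröger's bound is about $58.2$. In the plane we get $|\Omega|\mu_3<13.6\pi$. This improves Kröger's $24\pi$ but does not reach Pólya's $12\pi$. We do not claim that (3) is sharp for $k\ge3$; see, however, Remark 5.

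For $k=2$ we prove a stronger inequality. Put $\Theta(0)=0$ and, for $t>0$,
$$
\Theta(t)=t^{(N+2)/2}\quad(N\ge3),\qquad \Theta(t)=\frac{t^2}{\log(e+1/t)}\quad(N=2).
$$

**Theorem 3.** *There are constants $c,C>0$, depending only on $N$, with the following properties.*

*(a) Every regular $\Omega\subset\mathbb R^N$ satisfies*
$$
D_2(\Omega)\ge c\,\Theta(\mathcal A_2(\Omega))\qquad\text{and}\qquad \mu_2^*-|\Omega|^{2/N}\mu_2(\Omega)\ge c\,\Theta(\mathcal A_2(\Omega)).
$$

*(b) Both estimates are optimal. There are smooth bounded open sets $\Omega_\delta$, with $0<\mathcal A_2(\Omega_\delta)\to0$ as $\delta\to0$, for which both left-hand sides are at most $C\,\Theta(\mathcal A_2(\Omega_\delta))$.*

Part (a) strengthens (1), the Euclidean inequality of [CY] and the estimate of [WW]. Part (b) shows that quadratic stability fails in every dimension. Zhou and Zou [ZZ] recently found the same modulus for the second *Dirichlet* eigenvalue.

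### Methods

Folding of trial functions goes back to Nadirashvili [Na] and [GNP]. Freitas and Laugesen [FL] recast the construction of [BH] as one fold followed by a unique centering. We show that folding can be iterated, each fold giving orthogonality to one more function (Proposition 4). Theorem 1 then follows from the matrix comparison of [HLT], which was also used in [CY].

For Theorem 3, the main issue is the overlap of the two comparison balls, as in [BP, WW]. We show that the trial functions almost solve the eigenvalue equation, and we test that equation with an explicit vector field which detects the overlap.

Throughout, $c$ and $C$ denote positive constants depending only on $N$.

## 2. Weinberger's field

Write $y=r\theta$ with $r=|y|$. The eigenspace of $\lambda$ on $B$ is spanned by the functions $g(r)\theta_i$, where $g$ is the multiple of $r^{1-N/2}J_{N/2}(\sqrt\lambda\,r)$ with $g(1)=1$. We have $g(0)=0$, $g'>0$ on $[0,1)$ and $g'(1)=0$; see [We]. Set
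$$
G(r)=g(\min\{r,1\}),\qquad W(y)=G(r)\theta .
$$
The field $W$ is $C^1$, and both $W$ and its Jacobian matrix
$$
\nabla W=G'\,\theta\theta^T+\frac Gr\,(I-\theta\theta^T)
$$
are bounded and Lipschitz. Since $|\nabla W|^2>(N-1)|W|^2$ in $B$, we have $\lambda>N-1$.

The function $v=g/r$ solves $(r^{N+1}v')'=-\lambda r^{N+1}v$, so $v'<0$ on $(0,1]$. Also $G/r=1/r$ for $r\ge1$. Hence $G^2/r^2-1$ has the sign of $1-r$, and
$$
\Big|\frac{G^2}{r^2}-1\Big|\ge c\,\ell(y),\qquad\text{where }\ \ell(y):=\min\{1,|r-1|\}. \tag{4}
$$

## 3. Iterated folding

For a closed half-space $H$, let $\phi_H$ be the identity on $H$ and the reflection in $\partial H$ outside $H$. A *fold* is a map between $N$-dimensional Euclidean spaces of the form $\iota\circ\phi_H$, where $\iota$ is an affine isometry.

A composition $F$ of $m$ folds is 1-Lipschitz, and it is an isometry on each of at most $2^m$ convex polyhedra covering the space. So $\nabla F$ is orthogonal a.e., and $F$ pushes Lebesgue measure forward to a measure with density at most $2^m$.

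**Proposition 4.** *Let $\Omega\subset\mathbb R^N$ be nonempty, bounded and open, let $m\ge0$, and let $f_1,\dots,f_m\in L^1(\Omega)$. There is a composition $F:\mathbb R^N\to\mathbb R^N$ of $m$ folds (an isometry if $m=0$) such that*
$$
\int_\Omega W\circ F=0\qquad\text{and}\qquad\int_\Omega f_j\,W\circ F=0\quad(1\le j\le m).
$$

*Proof.* For $m=0$ only the centering in Step 4 is needed.

**Step 1: the parameter space.** Consider $\mathbb R^N\subset\mathbb R^{N+1}\subset\dots\subset\mathbb R^{N+m}$, and let $n_j$ be the $(N+j)$-th coordinate vector. Let $X$ be the set of tuples $L=(L_1,\dots,L_m)$ of mutually orthogonal lines through $0$ with $L_j\subset\mathbb R^{N+j}$. Put $E_0=\mathbb R^N$, and let $E_j=E_j(L)$ be the orthogonal complement of $L_1\oplus\dots\oplus L_j$ in $\mathbb R^{N+j}$. Each $E_j$ has dimension $N$.

Given $L_1,\dots,L_{j-1}$, the line $L_j$ is an arbitrary line in $E_{j-1}\oplus\mathbb Rn_j$. Thus $X$ is an iterated $\mathbb{RP}^N$-bundle, and so a closed manifold of dimension $Nm$. The spaces $E_m(L)$ form a vector bundle $E$ of rank $N$ over $X$.

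**Step 2: any $m$ continuous sections of $E$ have a common zero.** The rank of $E^{\oplus m}$ equals $\dim X$, and all its sections are homotopic. The mod 2 intersection number with the zero section is homotopy invariant [GP, Ch. 2]. It therefore suffices to exhibit a smooth section of $E^{\oplus m}$ with exactly one zero, that zero being nondegenerate.

Let $v_i$ be a unit vector spanning $L_i$, and let
$$
s_j(L)=n_j-\sum_{i=1}^m(v_i\cdot n_j)v_i
$$
be the projection of $n_j$ onto $E_m(L)$. All the $s_j$ vanish exactly when $L_1\oplus\dots\oplus L_m=\operatorname{span}(n_1,\dots,n_m)$. In that case $L_j\subset\operatorname{span}(n_1,\dots,n_j)$, so $L_j=\mathbb Rn_j$ by induction. Hence $(s_1,\dots,s_m)$ has exactly one zero.

Take a curve through this zero with $v_j(0)=n_j$. Then $\dot v_j\in\mathbb R^{N+j}$ and $\dot v_j\cdot n_j=0$. For $i<j$, orthogonality gives $\dot v_j\cdot n_i=-\dot v_i\cdot n_j=0$. So every $\dot v_j$ lies in $\mathbb R^N$, and consequently $\dot s_j=-\dot v_j$. The derivative of the section is therefore injective, and the zero is nondegenerate.

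**Step 3: a continuous family of folds.** Choose $R$ such that $|x|\le R$ on $\Omega$. Given $L\in X$, write a unit vector spanning $L_j$ as
$$
\cos\alpha\;n_j+\sin\alpha\;p,\qquad \alpha\in[0,\pi/2],\quad p\in E_{j-1},\quad|p|=1 .
$$
Put $q=\cos\alpha\;p-\sin\alpha\;n_j$. Then $E_j=(E_{j-1}\cap p^\perp)\oplus\mathbb Rq$. Define a fold $T_j:E_{j-1}\to E_j$ by
$$
T_j(z+sp)=z+\min\{s,\ 2R\cos\alpha-s\}\,q\qquad(z\in E_{j-1}\cap p^\perp,\ s\in\mathbb R). \tag{5}
$$
Since $\cos\alpha\ge0$, we have $|T_jx|\le|x|$.

The tuple $L$ determines $\alpha$, and it determines $p$ except in two cases.

* If $\alpha=0$, then $p$ is arbitrary, but $T_jx=x$ for $|x|\le R$.
* If $\alpha=\pi/2$, then $p$ is determined up to sign, and $T_j(z+sp)=z+|s|n_j$ does not depend on that sign.

So the restriction of $T_j$ to $\{|x|\le R\}$ depends only on $L$.

This restriction is jointly continuous in $(L,x)$, where $x\in E_{j-1}(L)$ and $|x|\le R$. Indeed, suppose $(L^i,x^i)\to(L,x)$. Every subsequence has a further subsequence along which $(\alpha^i,p^i)$ converges. The limit is an admissible choice for $L$, and (5) passes to the limit.

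Consequently $F_L(x)=T_m\circ\dots\circ T_1(x)\in E_m(L)$ is continuous on $X\times\overline\Omega$, and $|F_L(x)|\le R$ there.

**Step 4: centering.** Extend $W$ to $\mathbb R^{N+m}$ by the same formula. It maps each linear subspace into itself. We claim that there is a unique $z_L\in E_m(L)$ with
$$
\int_\Omega W(F_L(x)-z_L)\,dx=0 . \tag{6}
$$
For existence, minimize over $E_m(L)$ the coercive $C^1$ function $z\mapsto\int_\Omega\mathcal G(|F_L(x)-z|)\,dx$, where $\mathcal G'=G$.

For uniqueness, write $y=r\theta$ and $\tilde y=\tilde r\tilde\theta$. Then
$$
(W(y)-W(\tilde y))\cdot(y-\tilde y)=(G(r)-G(\tilde r))(r-\tilde r)+(G(r)\tilde r+G(\tilde r)r)(1-\theta\cdot\tilde\theta).
$$
This is nonnegative, and it is positive when $y,\tilde y$ are linearly independent. If (6) had two distinct solutions, $F_L(x)$ would thus lie on the line through them for a.e. $x\in\Omega$. This is impossible, because the push-forward measure has a density and $N\ge2$.

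Taking the scalar product of (6) with $z_L$ shows that $|z_L|\le R$. Boundedness and uniqueness imply that $L\mapsto z_L$ is continuous.

**Step 5: conclusion.** The maps $L\mapsto\int_\Omega f_j\,W(F_L-z_L)$, for $1\le j\le m$, are continuous sections of $E$. By Step 2 they have a common zero $L$. Take $F=\iota(F_L-z_L)$, where $\iota:E_m(L)\to\mathbb R^N$ is a linear isometry. Since $W\circ\iota=\iota\circ W$, this map has the required properties. ∎

## 4. Proofs of Theorem 1 and Corollary 2

### Proof of Theorem 1

We may assume $\mu_k>0$ and, by scaling, $|\Omega|=2^{k-1}\omega_N$. Write $D=D_k(\Omega)$. Let $(u_j)$ be an orthonormal basis of eigenfunctions with $u_0$ constant. The space
$$
\mathcal H=\{u\in H^1(\Omega):u\perp u_0,\dots,u_{k-1}\text{ in }L^2(\Omega)\}
$$
is a Hilbert space for the scalar product $\int_\Omega\nabla u\cdot\nabla v$. On it, the form $\int_\Omega u^2$ has eigenvalues $1/\mu_j$, $j\ge k$. By Ky Fan's maximum principle,
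$$
\sum_{i=1}^N\int_\Omega\psi_i^2\le\sum_{j=k}^{k+N-1}\frac1{\mu_j}=\frac N\lambda+D\qquad\text{for all orthonormal }\psi_1,\dots,\psi_N\in\mathcal H. \tag{7}
$$

Apply Proposition 4 with $m=k-1$ and $f_j=u_j$. The components $\varphi_1,\dots,\varphi_N$ of $W\circ F$ belong to $\mathcal H$. Let $\rho$ be the density of the push-forward of $1_\Omega\,dx$ by $F$, and put $\sigma=2^{k-1}1_B-\rho$. Then
$$
\sigma\ge0\text{ in }B,\qquad\sigma\le0\text{ outside }B,\qquad|\sigma|\le2^{k-1},\qquad\int\sigma=0 .
$$

Let $M_{ij}=\int_\Omega\varphi_i\varphi_j$ and $K_{ij}=\int_\Omega\nabla\varphi_i\cdot\nabla\varphi_j$. Since $\nabla F$ is orthogonal a.e.,
$$
M=\int\rho\,G^2\theta\theta^T,\qquad K=\int\rho\Big[G'^2\theta\theta^T+\frac{G^2}{r^2}(I-\theta\theta^T)\Big].
$$
The matrix $M$ is positive definite, and so is $K\ge\mu_kM$. Composing $F$ with a rotation, we may assume that $K$ is diagonal.

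If $\rho$ is replaced by $2^{k-1}1_B$, the two integrals become $aI$ and $\lambda aI$, where $a=\frac{2^{k-1}}N\int_BG^2$. Using $\int\sigma=0$, we obtain
$$
M=aI+Z+P,\qquad K=\lambda aI-Z-Q, \tag{8}
$$
where
$$
Z=-\int\sigma\,\theta\theta^T,\qquad P=\int\sigma(1-G^2)\theta\theta^T,
$$
$$
Q=\int\sigma\Big[G'^2\theta\theta^T+\Big(\frac{G^2}{r^2}-1\Big)(I-\theta\theta^T)\Big].
$$
Here $\operatorname{tr}Z=0$. The matrices $P$ and $Q$ are positive semidefinite, by the signs of $\sigma$ and the properties of $G$ in Section 2.

Put $\kappa_i=\lambda a-Z_{ii}=K_{ii}+Q_{ii}>0$. Then $\sum_i\kappa_i=N\lambda a$, and
$$
\frac{M_{ii}}{K_{ii}}=\frac{a+Z_{ii}}{\kappa_i}+\frac{P_{ii}}{\kappa_i}+\frac{M_{ii}Q_{ii}}{K_{ii}\kappa_i},\qquad
\frac{a+Z_{ii}}{\kappa_i}=\frac1\lambda+\frac{1+\lambda}{\lambda^2a}\Big(Z_{ii}+\frac{Z_{ii}^2}{\kappa_i}\Big).
$$
Apply (7) to $\psi_i=\varphi_i/\sqrt{K_{ii}}$ and use $\operatorname{tr}Z=0$. This gives
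$$
D\ \ge\ \sum_i\frac{M_{ii}}{K_{ii}}-\frac N\lambda\ =\ \sum_i\frac1{\kappa_i}\Big[\frac{1+\lambda}{\lambda^2a}Z_{ii}^2+P_{ii}+\frac{M_{ii}}{K_{ii}}Q_{ii}\Big]\ \ge\ 0. \tag{9}
$$
Finally, (3) follows because $\mu_j\ge\mu_k$ for $j\ge k$. ∎

### Proof of Corollary 2

By (3), it suffices to show that $\lambda^{N/2}\omega_N^2\,2^{k-1}/k<(2\pi)^N$. Since $2^{k-1}/k$ is nondecreasing in the integer $k$, we may take $k=N$. The inequality then reads
$$
\lambda^{N/2}<2N\,\Gamma(N/2+1)^2 .
$$

The function $u=y_1(3-|y|^2)$ has mean zero on $B$, satisfies the Neumann condition, and has $-\Delta u=2(N+2)y_1$. With $n=N+2\ge4$, its Rayleigh quotient gives
$$
\lambda\le\frac{2n\big(\frac3n-\frac1{n+2}\big)}{\frac9n-\frac6{n+2}+\frac1{n+4}}=\frac{n(n+3)(n+4)}{n^2+8n+18}<n-\frac12=N+\frac32 .
$$
The strict inequality is equivalent to $n^2+4n>18$.

It remains to show that $b_N:=2N\,\Gamma(N/2+1)^2/(N+\frac32)^{N/2}>1$. For $N\le10$ this follows from the table.

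| $N$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|
| numerator $\ge$ | 4 | 10.6 | 32 | 110 | 432 | 1894 | 9216 | 49300 | 288000 |
| denominator $\le$ | 3.5 | 9.6 | 31 | 108 | 422 | 1791 | 8146 | 39400 | 202000 |

For $N\ge9$,
$$
\frac{b_{N+2}}{b_N}=\frac{(N+2)^3}{4N(N+\frac72)}\Big(1+\frac2{N+\frac32}\Big)^{-N/2}>\frac{N+2}{4e}>1 .
$$
Induction completes the proof. ∎

**Remark 5.** Any dimension-independent replacement for $2^{k-1}$ in (3) must grow exponentially in $k$. On $B$, modes of angular degree at least 2 have eigenvalue at least $2N$. Nonconstant radial modes, and degree-one modes beyond the first, have eigenvalue at least $j_{N/2,1}^2>2N$, where $j_{N/2,1}$ is the first positive zero of $J_{N/2}$. So for $N=k-1\ge2$,
$$
\Big(\frac{\mu_k(B)}\lambda\Big)^{N/2}\ge\Big(\frac{2N}{N+3/2}\Big)^{N/2}\ge e^{-3/4}\,2^{(k-1)/2}.
$$

## 5. Proof of Theorem 3(a)

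Take $k=2$ and $|\Omega|=2\omega_N$. We have
$$
D=D_2(\Omega)\le N\Big(\frac1{\mu_2}-\frac1\lambda\Big). \tag{10}
$$
If $\mu_2\ge\lambda/2$, the second inequality in (a) follows from the first and (10). If $\mu_2<\lambda/2$, it is trivial because $\mathcal A_2\le2$. For the same reason, it suffices to prove the first inequality when $D\le D_0$, for a small constant $D_0=D_0(N)\le1$. We keep the notation of the proof of Theorem 1.

**Step 1: consequences of (9).** Since $K_{ii}\le\kappa_i\le N\lambda a$, (9) gives $|Z_{ii}|\le C\sqrt D$ and $\operatorname{tr}P\le CD$. For $D_0$ small, it follows that $M_{ii}\ge a/2$. Then (9) also gives $\operatorname{tr}Q\le CD$.

As $P$ and $Q$ are positive semidefinite, all their entries are $O(D)$. As $K$ is diagonal, (8) gives $Z_{ij}=-Q_{ij}$ for $i\ne j$. Therefore
$$
|M-aI|+|K-\lambda aI|\le C\sqrt D. \tag{11}
$$
The bound on $\operatorname{tr}Q$ and (4) give the first of the following two estimates:
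$$
\int|\sigma|\,\ell\le CD,\qquad\int|\sigma|\le C\sqrt D. \tag{12}
$$
For the second, split the integral over $\{\ell<s\}$ and $\{\ell\ge s\}$. This gives $\int|\sigma|\le Cs+CD/s$ for all $0<s\le1$, and we optimize in $s$.

**Step 2: an approximate eigenvalue equation.** Put $\mathcal R(u,v)=\int_\Omega(\nabla u\cdot\nabla v-\lambda uv)$. We claim that
$$
|\mathcal R(\varphi_i,v)|\le C\sqrt D\,\|\nabla v\|_{L^2(\Omega)}\qquad\text{for all }v\in H^1(\Omega). \tag{13}
$$
Let $\mathcal S=\operatorname{span}(\varphi_1,\dots,\varphi_N)$. The decomposition
$$
H^1(\Omega)=\operatorname{span}(u_0,u_1)\oplus\mathcal S\oplus(\mathcal H\ominus\mathcal S)
$$
is orthogonal for the Dirichlet form, so we may treat the summands separately. On the first, $\mathcal R(\varphi_i,\cdot)$ vanishes. On the second, (13) follows from (11).

Let $w$ be a unit vector of $\mathcal H\ominus\mathcal S$. Put $m_i=\int_\Omega\psi_i^2=M_{ii}/K_{ii}$. Then $m_i\le C$ by (11), and $\sum_im_i\ge N/\lambda$ by (9). Replacing one $\psi_i$ by $(\psi_i+tw)/\sqrt{1+t^2}$ in (7), we get
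$$
\int_\Omega(\psi_i+tw)^2\le(1+t^2)(m_i+D).
$$
Hence $2t\int_\Omega\psi_iw\le D+t^2(m_i+D)$ for all real $t$, and so $(\int_\Omega\psi_iw)^2\le D(m_i+D)\le CD$. Since $\mathcal R(\varphi_i,w)=-\lambda\sqrt{K_{ii}}\int_\Omega\psi_iw$, this proves (13).

Now let $\Psi\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and set
$$
f=\nabla W:\nabla\Psi-\lambda W\cdot\Psi .
$$
We have $\sum_i\mathcal R(\varphi_i,\Psi_i\circ F)=\int\rho f$. Also $\int_Bf=0$, because the components of $W$ are Neumann eigenfunctions of $B$. So (13) and $\rho\le2$ give
$$
\Big|\int\sigma f\Big|\le C\sqrt D\,\|\nabla\Psi\|_{L^2(\mathbb R^N)}. \tag{14}
$$

**Step 3: the overlap.** The map $F$ is a single fold, so its image is a half-space $\{y\cdot\nu\le b\}$ with $|\nu|=1$. The identity $\int\rho\,W\cdot\nu=0$ forces $b>0$. Put $\delta=\max\{1-b,0\}\in[0,1)$. We claim that
$$
\Theta(\delta)\le CD. \tag{15}
$$
Assume $\delta>0$ and put $\varepsilon=\sqrt\delta$. Note that
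$$
\sigma=2\cdot1_B\qquad\text{on }\{y\cdot\nu>1-\delta\}. \tag{16}
$$

*The test field.* Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define
$$
h(t)=\int_0^1\chi(st/\delta)\,s^{(N-3)/2}\,ds .
$$
Integration by parts gives
$$
th'(t)+\tfrac{N-1}2\,h(t)=\chi(t/\delta).
$$
Fix $\zeta\in C_c^\infty(\mathbb R^N)$ equal to 1 near $\overline B$, and put
$$
t=\tfrac12|y-\nu|^2,\qquad\beta=\frac{N-1}{2(\lambda-N+1)},\qquad V=y-\nu-(1+\beta)\,t\,y,\qquad\Psi=\zeta\,h(t)\,V .
$$

*Size of $\Psi$.* Let $d=|y-\nu|$. The function $h(t)$ is a fixed smooth function of $(y-\nu)/\varepsilon$, equal to a constant times $(\varepsilon/d)^{N-1}$ for $d\ge\sqrt2\,\varepsilon$. The field $\zeta V$ is smooth, compactly supported and independent of $\delta$, and it vanishes at $\nu$. Hence
$$
|\nabla^j\Psi|\le C\varepsilon^{N-1}(\varepsilon+d)^{2-N-j},\qquad j=0,1,2 .
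$$
It follows that
$$
|f|\le C,\qquad\operatorname{Lip}f\le C/\varepsilon,\qquad\|\nabla\Psi\|_{L^2}^2\le C\varepsilon^N\Lambda, \tag{17}
$$
where $\Lambda=1$ for $N\ge3$ and $\Lambda=\log(e+1/\delta)$ for $N=2$.

*The function $f$ on the sphere.* On $\partial B$ we have $W=\theta$ and $\nabla W=I-\theta\theta^T$. So there $f=\operatorname{div}_\tau\Psi-\lambda\Psi\cdot\theta$, where $\tau$ denotes tangential differentiation. Moreover, on $\partial B$,
$$
t=1-\theta\cdot\nu,\qquad V=\nabla_\tau t-\beta t\theta,\qquad|\nabla_\tau t|^2=t(2-t),\qquad\operatorname{div}_\tau V=(N-1)(1-t-\beta t).
$$
By the choice of $\beta$,
$$
\begin{aligned}
f(\theta)&=t(2-t)h'+\big[(N-1)(1-t)+(\lambda-N+1)\beta t\big]h\\
&=(2-t)\big(th'+\tfrac{N-1}2h\big)=(2-t)\,\chi(t/\delta).
\end{aligned}
$$

*Proof of (15).* Let $f_0(y)=f(y/|y|)$. This function is nonnegative and vanishes outside the cone $\{\theta\cdot\nu>1-\delta\}$. In that cone, $\sigma\ge0$ for $r<1$, and $\sigma=0$ for $r\ge1$ by (16). Thus $\sigma f_0\ge0$ a.e.

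On the set $\{\theta\cdot\nu>1-\delta/2,\ 1-\delta/2<r<1\}$ we have $y\cdot\nu>1-\delta$. There $\sigma=2$ and $f_0\ge1$. This set has measure at least $c\varepsilon^{N+1}$.

Finally, (17) gives $|f-f_0|\le C\ell/\varepsilon$. Combining these facts with (12), (14) and (17), we get
$$
c\,\varepsilon^{N+1}\le\int\sigma f_0\le\Big|\int\sigma f\Big|+\frac C\varepsilon\int|\sigma|\,\ell\le C\sqrt{D\Lambda}\;\varepsilon^{N/2}+\frac{CD}\varepsilon .
$$
One of the last two terms is at least half of the left-hand side. In either case $D\ge c\,\varepsilon^{N+2}/\Lambda=c\,\Theta(\delta)$, which is (15).

**Step 4: conclusion.** The set $F^{-1}(0)$ consists of two points at distance $2b$. Let $U$ be the union of the unit balls centered at these points. Then $F^{-1}(B)\subset U$, so by (12)
$$
|\Omega\setminus U|\le\int_{\mathbb R^N\setminus B}\rho\le C\sqrt D .
$$
Move each ball a distance $\delta$ away from the other. This produces a union $U'$ of two disjoint unit balls with $|U\setminus U'|\le C\delta$. Since $|U'|=|\Omega|$,
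$$
\mathcal A_2(\Omega)\le\frac{2|\Omega\setminus U'|}{|\Omega|}\le C(\sqrt D+\delta).
$$
The function $\Theta$ is increasing, satisfies $\Theta(2t)\le C\Theta(t)$, and is at most $t^2$ on $[0,1]$. Hence, by (15),
$$
\Theta(\mathcal A_2(\Omega))\le C\big(\Theta(\sqrt D)+\Theta(\delta)\big)\le CD.\qquad∎
$$

## 6. Proof of Theorem 3(b)

We flatten a ball near one boundary point and place it next to its mirror image. The following lemma bounds the cost of the flattening.

**Lemma 6.** *There is $\eta_0=\eta_0(N)>0$ with the following property. Let $\xi$ be a smooth vector field on $\mathbb R^N$ with $\|\nabla\xi\|_\infty\le\eta_0$ and*
$$
\int_{\partial B}(\xi\cdot\theta)\,\theta\theta^T=0. \tag{18}
$$
*Put $B_\xi=(\mathrm{id}+\xi)(B)$ and $\mathcal E=\int_B|\nabla\xi|^2$. Then $\big||B_\xi|-\omega_N\big|\le C\mathcal E$ and $\mu_1(B_\xi)\ge\lambda-C\mathcal E$.*

*Proof.* For $\eta_0$ small, $\mathrm{id}+\xi$ is a diffeomorphism. Put $J=\det(I+\nabla\xi)$ and $A=J(I+\nabla\xi)^{-1}(I+\nabla\xi)^{-T}$. Then
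$$
J=1+\operatorname{div}\xi+O(|\nabla\xi|^2),\qquad A=(1+\operatorname{div}\xi)I-\nabla\xi-\nabla\xi^T+O(|\nabla\xi|^2).
$$
The trace of (18) gives $\int_B\operatorname{div}\xi=0$, and the volume estimate follows.

The form $\int_{B_\xi}(|\nabla u|^2-\lambda u^2)$ pulls back to
$$
q(v)=\int_B(A\nabla v\cdot\nabla v-\lambda Jv^2).
$$
Write $q=q_0+q_1$, where $q_0$ is the form for $\xi=0$.

Let $\phi=p\cdot W$, with $p\in\mathbb R^N$, be in the $\lambda$-eigenspace of $B$. The part of the integrand of $q_1(\phi)$ that is linear in $\xi$ is
$$
(|\nabla\phi|^2-\lambda\phi^2)\operatorname{div}\xi-2(\nabla\xi\,\nabla\phi)\cdot\nabla\phi=\operatorname{div}\big[(|\nabla\phi|^2-\lambda\phi^2)\xi-2(\xi\cdot\nabla\phi)\nabla\phi\big].
$$
Its integral over $B$ equals $\int_{\partial B}\big(|p|^2-(1+\lambda)(p\cdot\theta)^2\big)\,\xi\cdot\theta$, which vanishes by (18). Since $\|\phi\|_{C^1(\overline B)}\le C\|\phi\|_{L^2(B)}$, we obtain for all $w\in H^1(B)$
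$$
|q_1(\phi)|\le C\mathcal E\|\phi\|_{L^2}^2,\qquad|q_1(\phi,w)|\le C\sqrt{\mathcal E}\,\|\phi\|_{L^2}\|w\|_{H^1},\qquad|q_1(w)|\le C\eta_0\|w\|_{H^1}^2 .
$$

Suppose $\int_Bv=0$. Write $v=\phi+w$, with $\phi$ in the $\lambda$-eigenspace and $w$ orthogonal to that eigenspace and to the constants. The spectral gap above $\lambda$ gives $q_0(v)=q_0(w)\ge c\|w\|_{H^1}^2$. For $\eta_0$ small, Young's inequality then yields
$$
q(v)\ge-C\mathcal E\|\phi\|_{L^2}^2\ge-C\mathcal E\int_BJv^2 .
$$
This holds on a subspace of codimension one, so the max–min principle gives $\mu_1(B_\xi)\ge\lambda-C\mathcal E$. ∎

**The sets $\Omega_\delta$.** Fix a unit vector $\nu$, let $\delta=\varepsilon^2$ be small, and put $d=|y-\nu|$. With $\chi$ as in Section 5, define
$$
\eta=\chi\Big(\frac d{4\varepsilon}\Big)\quad(N\ge3),\qquad\eta=\chi\Big(\frac12+\frac{\log(d/(2\varepsilon))}{\log(1/\varepsilon)}\Big)\quad(N=2).
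$$
This smooth function equals 1 for $d\le2\varepsilon$. It vanishes for $d\ge4\varepsilon$ if $N\ge3$, and for $d\ge2\sqrt\varepsilon$ if $N=2$. In both cases
$$
|\nabla\eta|\le C/\varepsilon,\qquad\delta^2\int|\nabla\eta|^2\le C\,\Theta(\delta).
$$

Put $\xi(y)=-3\delta\,\eta(y)\,\nu+Sy$, where the symmetric matrix $S$ is chosen so that (18) holds. Such an $S$ exists because the linear map $S\mapsto\int_{\partial B}(S\theta\cdot\theta)\theta\theta^T$ on symmetric matrices is injective, as one sees by pairing with $S$. Moreover,
$$
|S|\le C\delta\int_{\partial B}\eta\le\begin{cases}C\delta^{(N+1)/2},&N\ge3,\\ C\delta^{5/4},&N=2.\end{cases}
$$
Thus $|S|=o(\delta)$, $\|\nabla\xi\|_\infty\le C\varepsilon$ and $\mathcal E\le C\Theta(\delta)=o(\delta)$.

Let $y\in\overline B$. If $d\le2\varepsilon$, then $(y+\xi)\cdot\nu\le1-3\delta+o(\delta)$. Otherwise $4\delta<d^2\le2-2y\cdot\nu$, and so $(y+\xi)\cdot\nu\le1-2\delta+o(\delta)$. Hence $\overline{B_\xi}\subset\{y\cdot\nu<1-\delta\}$ for small $\delta$.

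Let $\Omega_\delta$ be the union of $B_\xi$ and its mirror image in the hyperplane $\{y\cdot\nu=1-\delta\}$. This is a smooth set with two congruent components, so $\mu_2(\Omega_\delta)=\mu_1(B_\xi)$. Lemma 6, together with (10) after rescaling, gives
$$
\mu_2^*-|\Omega_\delta|^{2/N}\mu_2(\Omega_\delta)\le C\Theta(\delta),\qquad D_2(\Omega_\delta)\le C\Theta(\delta).
$$
In particular $\mathcal A_2(\Omega_\delta)\to0$, by part (a). It remains to prove that $\mathcal A_2(\Omega_\delta)\ge c\delta$ for small $\delta$.

**The asymmetry.** Points of $B$ within distance $o(1)$ of $\nu$ are moved by $O(\delta)$, and all other points of $B$ are moved by $o(\delta)$. Hence $|B_\xi\setminus B|=o(\delta)$. With the volume estimate of Lemma 6, this gives $|B_\xi\triangle B|=o(\delta)$.

Suppose that $\mathcal A_2(\Omega_\delta)=o(\delta)$ along a sequence $\delta\to0$. Then there are disjoint balls $B(z,R)$ and $B(z',R)$, each of volume $|B_\xi|$, whose union differs from $\Omega_\delta$ by a set of measure $o(\delta)$. Here $R=1+o(\delta)$. Since $\Omega_\delta\to B\cup(B+2\nu)$ in measure, we may label the balls so that $z\to0$ and $z'\to2\nu$.

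Neither $B(z',R)$ nor the mirror image of $B_\xi$ meets the half-space $\{y\cdot\nu<0\}$. Therefore
$$
\big|(B\triangle B(z,R))\cap\{y\cdot\nu<0\}\big|=o(\delta).
$$
The radial function of $B(z,R)$ is $R+z\cdot\theta+O(|z|^2)$. The integral of $|z\cdot\theta|$ over any hemisphere is a fixed positive multiple of $|z|$. It follows that $z=o(\delta)$.

By symmetry, $z'=(2-2\delta)\nu+o(\delta)$. But then $|z-z'|=2-2\delta+o(\delta)<2R$, which contradicts the disjointness of the two balls. ∎
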